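\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[unicode]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Solitons are determined by finitely many multipoles]{Solitons of the energy critical equation are determined by finitely many multipoles}
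\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the finite energy solutions of
\[ \Delta Q+|Q|^{\frac4{d-2}}Q=0 \quad\text{on } \R^d,\quad d\ge3, \]
without any assumption of sign or symmetry. We show that two solutions of energy at most $\Lambda$ which agree at infinity up to order $C\Lambda\log^{12}(2+\Lambda)$ are \emph{equal}. This count is optimal up to the logarithm: we construct solutions of energy $O(k)$ which are $O(|x|^{-k})$. The energy can be replaced by the Morse index. We also show that the leading multipole of a solution can have any degree, which answers a question of Duyckaerts, Kenig and Merle.

The proof is based on a Carleman estimate with many poles, which is uniform with respect to their positions. It gives a bound on the decay of solutions of Schr\"odinger equations with $J$ inverse square singularities which is almost linear in $J$.
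\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations and setting of the problem}

This article determines, up to a logarithmic factor, how much of its behavior at infinity is needed to identify a solution of
\begin{equation}\label{eq:ell}
\Delta Q+|Q|^{p-1}Q=0,\qquad Q\in\dot H^1(\R^d),\qquad p=\frac{d+2}{d-2},\quad d\ge3 .
\end{equation}
The nonzero solutions are the stationary solutions of the focusing energy critical wave equation, and we call them \emph{solitons}.

A radial soliton is, up to sign and scaling, the ground state $W$. It is identified by a single number, the coefficient of $|x|^{2-d}$ at infinity. This is used in the proof of the radial soliton resolution by Duyckaerts, Kenig and Merle \cite{DKM13}. Without symmetry, there are solitons of arbitrarily large energy \cite{Ding,dPMPP}, and no classification is known.

C\^ote and Laurent \cite{CL} described all the possible tails when the nonlinearity is analytic. For $d=3,4$, they attach to each finite energy solution defined near infinity a harmonic function
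\begin{equation}\label{eq:multipoles}
Q_L(x)=\sum_{\ell\ge0}|x|^{2-d-\ell}\,Y_\ell(x/|x|),
\end{equation}
where $Y_\ell$ is a spherical harmonic of degree $\ell$. They prove that this correspondence is a bijection between germs. Thus a solution defined near infinity is determined by the whole sequence of its \emph{multipoles} $Y_\ell$, and by no finite part of it.

For solutions defined on all of $\R^d$ one may hope for much more. How many multipoles does it take to identify a soliton? In particular, how fast can a soliton decay? The second question is raised in \cite[Remark 3.2]{DKM16}. Orders of vanishing also enter the interaction between bubbles in the nonradial dynamics, see \cite[Section 1]{CHS}.

The difficulty is that only the scale invariant norm $L^{d/2}$ of the potential $|Q|^{p-1}$ is controlled by the energy. A soliton may consist of many bubbles, whose positions and scales are unknown and may be arbitrarily far apart. The usual quantitative forms of unique continuation \cite{DF88,BK} involve pointwise norms of the coefficients, and they degenerate in this situation.

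\subsection{The functional setting}

We write $2^*=p+1$ and
\[ \E(Q)=\int|\nabla Q|^2=\int|Q|^{2^*} \]
for a solution of \eqref{eq:ell}. Solitons satisfy $\E(Q)\ge\E(W)$. Solutions are of class $C^2$, and the Kelvin transform $|x|^{2-d}Q(x/|x|^2)$ extends to a solution with the same energy.

We use the following theorem of Bers \cite{Bers}. If $\Delta w+Vw=0$ near $0$, with $V$ H\"older continuous, and $w$ does not vanish to infinite order at $0$, then $w=P+o(|x|^k)$ for a nonzero homogeneous harmonic polynomial $P$ of some degree $k$. Together with strong unique continuation and the Kelvin transform, it gives for every soliton
\begin{equation}\label{eq:degree}
Q(x)=|x|^{2-d-2k}P(x)+o(|x|^{2-d-k})\quad\text{as } |x|\to+\infty .
\end{equation}
We call $k$ the \emph{degree} of $Q$. The linearized operator is $L_Q=-\Delta-p|Q|^{p-1}$. We denote by $\ind Q$ and $\nul Q$ its Morse index and the dimension of its kernel in $\dot H^1$. Finally, we set
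\[ \mathcal N(\Lambda)=\Lambda\log^{12}(2+\Lambda). \]
Unless otherwise stated, the constants $c,C>0$ depend only on $d$.

\subsection{Main results on the semilinear equation}

Our first statement is the main one.

\begin{thm}[Determination by the tail]\label{th:tail}
Let $d\ge3$. There exists $C>0$ such that the following holds for every $\Lambda\ge\E(W)$.

1) Let $Q_1,Q_2$ be solutions of \eqref{eq:ell} with $\E(Q_1),\E(Q_2)\le\Lambda$. If
\[ Q_1(x)-Q_2(x)=O\big(|x|^{-C\mathcal N(\Lambda)}\big)\quad\text{as } |x|\to+\infty, \]
then $Q_1=Q_2$. The same is true if $Q_1-Q_2=O(|x-x_0|^{C\mathcal N(\Lambda)})$ near some point $x_0$. In particular, the degree of a soliton $Q$ is at most $C\mathcal N(\E(Q))$.

2) If $\E(Q)\le\Lambda$, and $w\in\dot H^1$ satisfies $L_Qw=0$ and $w=O(|x|^{-C\mathcal N(\Lambda)})$, then $w=0$.
\end{thm}

No nondegeneracy, compactness or analyticity is assumed. In terms of the scattering operator of \cite{CL}, the result reads as follows.

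\begin{cor}\label{cor:multipoles}
Let $d\in\{3,4\}$. A soliton of energy at most $\Lambda$ is determined, among such solitons, by its multipoles $Y_\ell$ with $\ell\le C\mathcal N(\Lambda)$.
\end{cor}

To our knowledge, only the versions of these statements involving all orders were available, see \cite[Theorem 1.2 and Corollary 1.3]{CL}. The next result shows that the number of multipoles has to grow at least linearly with the energy.

\begin{thm}[Solitons with fast decay]\label{th:examples}
Let $d\ge3$ and let $k\ge1$ be an integer.

1) There exists a soliton of degree exactly $k$.

2) There exists a soliton of degree at least $k$ with $\E(Q)\le Ck$.
\end{thm}

Part 1) answers the question of \cite[Remark 3.2]{DKM16}. By part 2) and Theorem~\ref{th:tail}, for large $\Lambda$,
\[ c\Lambda\le\max\{\text{degree of }Q:\ \E(Q)\le\Lambda\}\le C\Lambda\log^{12}\Lambda . \]
The proof of Theorem~\ref{th:examples} uses equivariant minimization, as in Ding \cite{Ding}, Clapp \cite{Clapp} and Clapp, Pistoia and Weth \cite{CPW}. A solution invariant under the Hopf action, whose gradient vanishes along two circles of zeros, is discussed in \cite{CHS}. The main point in 2) is the choice of a group of order $O(k)$.

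The parameter $\Lambda$ also has a spectral meaning.

\begin{prop}\label{prop:index}
Every soliton satisfies
\[ c\,\E(Q)\le\ind Q\le\ind Q+\nul Q\le C\,\E(Q). \]
Hence $\E$ can be replaced by the Morse index in Theorem~\ref{th:tail}, Corollary~\ref{cor:multipoles} and Theorem~\ref{th:examples}.
\end{prop}

The upper bound is the Cwikel--Lieb--Rozenblum inequality. The lower bound is a quantitative form of Farina's result \cite{Farina} that finite index implies finite energy. It is a short application of Korevaar's method \cite{Kor,GNY}.

\subsection{Main result on linear equations with several poles}

A nonzero rational function with $J$ simple poles cannot decay faster than $|z|^{-J}$. Theorem~\ref{th:tail} follows from an analogue of this fact for Schr\"odinger operators.

\begin{thm}\label{th:linear}
Let $d\ge3$ and $A\ge1$. There exists $C=C(d,A)$ with the following property. Let $X\subset\R^d$ be a set of $J\ge1$ points and $\delta(x)=\dist(x,X)$. Let $w\in H^2_{\mathrm{loc}}(\R^d\setminus X)$ satisfy
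\[ |\Delta w|\le A\,\delta^{-2}|w|\quad\text{on }\R^d\setminus X,\qquad w=O(\delta^{-A})\quad\text{near }X. \]
If $w=O(|x|^{-C\mathcal N(J)})$ as $|x|\to+\infty$, then $w=0$.
\end{thm}

The constant does not depend on the positions of the points. The exponent cannot be less than linear in $J$, even for harmonic functions: alternating unit charges at the vertices of a regular $2k$-gon have a potential which is $O(|x|^{2-d-k})$.

For one point, the statement belongs to the theory of unique continuation with inverse square potentials \cite{Pan}. In dimension $2$, Carleman weights with many poles were used by Donnelly and Fefferman \cite{DF90}. They are available there because every subharmonic weight is admissible, which fails for $d\ge3$.

Our starting point is that the Hessian of $\log|x-y|$ has nonnegative trace on every $2$-plane. This property, called $2$-plurisubharmonicity \cite{HL}, is preserved by sums and implies the weak form of H\"ormander's bracket condition. A weight such as $\sum_{y\in X}N\log|x-y|$ is therefore a natural candidate. However, it has saddle points, where the classical theory does not apply, and it is only weakly pseudoconvex. Making it strictly pseudoconvex at every scale would cost an amount depending on the geometry of $X$. The proof goes as follows:
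\begin{itemize}
\item we prove three local estimates, one of which allows saddle points and has an explicit dependence on the amount of convexity (Section~\ref{s:local});
\item we add convexity around each $y\in X$ only at the scales where the number of its neighbors changes, at a cost which is logarithmic in $J$ for each point (Section~\ref{s:weight});
\item we show that one of the three estimates applies around every point, and we patch them together (Section~\ref{s:general}).
\end{itemize}
The results on solitons are proved in Section~\ref{s:appl}.

\begin{remark}
The exponent $12$ has not been optimized. We do not know whether the logarithm can be removed from Theorems~\ref{th:tail} and~\ref{th:linear}.
\end{remark}

\section{Three local Carleman estimates}\label{s:local}

All functions are real valued. We write $\|\cdot\|$ for the $L^2$ norm and $\|f\|_\phi=\|e^\phi f\|$. We denote by $\kappa_\phi(x)$ the sum of the two smallest eigenvalues of the Hessian $\phi''(x)$. Equivalently, it is the minimum of the traces of $\phi''(x)$ on $2$-planes, so that $\kappa_{\phi+\psi}\ge\kappa_\phi+\kappa_\psi$.

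\subsection{Weights without critical point}

The first estimate is a variant of the one for convexified limiting weights in \cite{KSU}. What matters is that the lower bound required on $\kappa$ does not depend on $M$.

\begin{lem}\label{lem:regular}
Let $c_0>0$. There exists $C=C(d,c_0)$ such that the following holds. Assume that on the unit ball $B$,
\[ |\nabla\phi|\ge c_0M,\qquad |\nabla^j\phi|\le M\quad(1\le j\le4),\qquad\kappa_\phi\ge\kappa\ge C. \]
Then $\kappa^{1/2}(\|\nabla w\|_\phi+\|w\|_\phi)\le C\|\Delta w\|_\phi$ for all $w\in C_c^\infty(B)$.
\end{lem}

\begin{proof}
Note that $\kappa\le2M$. Let $v=e^\phi w$. Then $e^\phi\Delta w=\mathsf Av-\mathsf Bv$, where $\mathsf A=\Delta+|\nabla\phi|^2$ and $\mathsf B=2\nabla\phi\cdot\nabla+\Delta\phi$. Integration by parts gives
\[ \|\Delta w\|_\phi^2=\|\mathsf Av\|^2+\|\mathsf Bv\|^2+\int4\phi''(\nabla v,\nabla v)+4\phi''(\nabla\phi,\nabla\phi)v^2-(\Delta^2\phi)v^2. \]
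Let $n=\nabla\phi/|\nabla\phi|$ and $b=\phi''(n,n)$. For $\xi\perp n$ we have $\phi''(\xi,\xi)\ge(\kappa-b)|\xi|^2$. Hence
\[ \phi''(\nabla v,\nabla v)\ge(\kappa-b)|\nabla v|^2-CM|\partial_nv||\nabla v|. \]
Moreover $M\|\partial_nv\|\le C(\|\mathsf Bv\|+M\|v\|)$, and
\[ \int b\,(|\nabla\phi|^2v^2-|\nabla v|^2)=\int bv\,\mathsf Av-\frac12\int(\Delta b)v^2,\qquad|b|+|\Delta b|\le CM. \]
By Young's inequality,
\[ \|\Delta w\|_\phi^2\ge\tfrac12\|\mathsf Av\|^2+(4\kappa-C)\|\nabla v\|^2-CM^2\|v\|^2. \]
Testing $\mathsf Av$ against $v$ gives $M^2\|v\|^2\le C\|\nabla v\|^2+CM^{-2}\|\mathsf Av\|^2$. Since $\kappa\le 2M$, for $\kappa$ large we obtain $\kappa(\|\nabla v\|^2+M^2\|v\|^2)\le C\|\Delta w\|_\phi^2$. This implies the result.
\end{proof}

\subsection{Quadratic weights}

The next lemma deals with saddle points.

\begin{lem}\label{lem:quadratic}
Let $\phi$ be a polynomial of degree $2$ on $\R^d$, $d\ge3$, with $|\phi''|\le\mu$ and $\kappa_\phi\ge2\kappa>0$. Then for all $w\in C_c^\infty(\R^d)$,
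\[ \kappa\mu^{-1/2}\|\nabla w\|_\phi+\kappa\|w\|_\phi\le C\|\Delta w\|_\phi. \]
\end{lem}

\begin{proof}
\emph{Step 1. Reduction to a model.} We may assume that $\phi''$ is diagonal, with entries $\mu_1\le\mu_2\le\dots\le\mu_d$. Let
\[ \mu_0=\max(-\mu_1,\kappa/2)\le\mu,\qquad\e=\frac{\kappa}{2\mu_0}\in(0,1],\qquad\lambda=1+\e. \]
Then $\mu_1\ge-\mu_0$ and $\mu_2\ge\lambda\mu_0$. So $\phi=\phi_0+\phi_1$, where
\[ \phi_0=\tfrac{\mu_0}2(-x_1^2+\lambda|x'|^2),\qquad x=(x_1,x'), \]
and $\phi_1$ is a convex polynomial of degree at most $2$.

We can write $e^{2\phi_1(x)}=\int e^{2a\cdot x}d\gamma(a)$ for a positive, possibly degenerate, Gaussian measure $\gamma$. Each weight $\phi_0+a\cdot x$ is a translate of $\phi_0$, up to a constant. It is therefore enough to prove the squared inequality for $\phi_0$, and then to integrate in $a$. After scaling, we may assume that $\phi=\phi_0$ with $\mu_0=1$, and we have to show that
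\begin{equation}\label{eq:model}
\e^2\big(\|\nabla w\|_\phi^2+\|w\|_\phi^2\big)\le C\|\Delta w\|_\phi^2.
\end{equation}

\emph{Step 2. Separation of variables.} Let $v=e^\phi w$, and consider the annihilation operators $a=(\partial_1+x_1)/\sqrt2$ and $b_i=(\partial_i+\lambda x_i)/\sqrt{2\lambda}$, $i\ge2$. Then $e^\phi\partial_1w=\sqrt2\,av$ and $e^\phi\partial_iw=-\sqrt{2\lambda}\,b_i^*v$, so that
\[ e^\phi\Delta w=4Pv,\qquad P=\frac12a^2+\frac\lambda2\sum_{i\ge2}(b_i^*)^2. \]
The left-hand side of \eqref{eq:model} is at most $C\e^2\langle(\Xi+H)v,v\rangle$, where
\[ \Xi=\frac12a^*a+\frac14,\qquad H=\frac12\sum_{i\ge2}b_i^*b_i+\frac{d-1}4. \]
These operators respect the decomposition into spherical harmonics in $x'$. Fix such a harmonic, of degree $\ell$, and let $\nu=\frac\ell2+\frac{d-3}4\ge0$. Products of Hermite and Laguerre functions give an orthonormal basis $(e_{\xi,\eta})$ of the corresponding subspace. Here $\xi\in\frac14+\frac12\N$ and $\eta\in\nu+\frac12+\N$ are the eigenvalues of $\Xi$ and $H$, and
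\begin{gather*}
Pe_{\xi,\eta}=\alpha(\xi-\tfrac12)\,e_{\xi-1,\eta}+\beta(\eta+\tfrac12)\,e_{\xi,\eta+1},\\
\alpha(s)=(s^2-\tfrac1{16})^{1/2},\qquad\beta(s)=\lambda(s^2-\nu^2)^{1/2}.
\end{gather*}
Since $P$ increases $\eta-\xi$ by $1$, the subspaces on which $\eta-\xi$ is fixed have orthogonal images. We can thus work on a single chain $(\xi_j,\eta_j)=(\xi_0+j,\eta_0+j)$, $j\ge0$. Its first element satisfies $\xi_0\le\frac34$ or $\eta_0=\nu+\frac12$.

Let $(v_j)$ be the coefficients of $v$ on this chain. They decay rapidly, and we put $v_{-1}=0$. For $j\ge-1$ let $\alpha_j=\alpha(\xi_0+j+\frac12)$ and $\beta_j=\beta(\eta_0+j+\frac12)$. The coefficients of $Pv$ are
\[ f_j=\beta_jv_j+\alpha_jv_{j+1},\qquad j\ge-1. \]
It remains to prove that
\begin{equation}\label{eq:chain}
\e^2\sum(\xi_j+\eta_j)v_j^2\le C\|f\|^2 .
\end{equation}

\emph{Step 3. An estimate with a lower order term.} Let $\sigma_j=\beta_j^2-\alpha_j^2$. We have $f_j^2-(\alpha_jv_j+\beta_jv_{j+1})^2=\sigma_j(v_j^2-v_{j+1}^2)$. Summation by parts gives
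\[ \|f\|^2\ge\sum_{j\ge0}(\sigma_j-\sigma_{j-1})v_j^2=2\sum_{j\ge0}(\lambda^2\eta_j-\xi_j)v_j^2. \]
Next, multiply $f_j$ by $v_{j+1}$ and sum. Using $\alpha_{j-1}\ge\xi_j-\frac34$, $\beta_j\le\lambda(\eta_j+\frac12)$ and $\eta_0\ge\frac12$, we find
\begin{equation}\label{eq:xi}
\sum(\xi_j-\lambda\eta_j)v_j^2\le\|f\|\|v\|+\tfrac34\|v\|^2.
\end{equation}
Combining these two inequalities yields
\begin{equation}\label{eq:eta}
2\e\sum\eta_jv_j^2\le2\|f\|^2+\tfrac52\|v\|^2.
\end{equation}

\emph{Step 4. A pointwise bound.} We claim that $\sup_j|v_j|\le C\|f\|$. Note that $\beta_j\ge j+1$.

If $\xi_0\le\frac34$, then $\alpha_j\le j+\frac54$, and
\[ |v_j|\le\frac{|f_j|}{j+1}+\Big(1+\frac1{4(j+1)}\Big)|v_{j+1}|,\qquad j\ge0. \]
By iteration, $|v_j|\le C\sum_{i\ge j}(i+1)^{-3/4}|f_i|\le C\|f\|$.

Otherwise $\xi_0\ge\frac54$, $\beta_{-1}=0$ and $\alpha_j\ge(j+2)/2$. Now $\sigma_j$ is a strictly convex quadratic function of $j$, which is negative at $j=-1$. So there is $j_0\ge0$ such that $\beta_j\le\alpha_j$ for $j<j_0$ and $\beta_j>\alpha_j$ for $j\ge j_0$. This gives
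\[ |v_{j+1}|\le|v_j|+\frac{|f_j|}{\alpha_j}\quad(-1\le j<j_0),\qquad|v_j|\le|v_{j+1}|+\frac{|f_j|}{\beta_j}\quad(j\ge j_0). \]
We sum the first inequalities from $-1$ and the second ones from $+\infty$. The claim follows from the Cauchy--Schwarz inequality.

At most $4/\e$ indices satisfy $\eta_j\le3/\e$. The claim therefore implies
\[ \|v\|^2\le C\e^{-1}\|f\|^2+\frac\e3\sum\eta_jv_j^2. \]
Inserting this in \eqref{eq:eta} gives $\e^2\sum\eta_jv_j^2\le C\|f\|^2$. Together with \eqref{eq:xi} and $\eta_j\ge\frac12$, this proves \eqref{eq:chain}.
\end{proof}

\subsection{Radial weights}

The last estimate combines convexity with the gaps in the spectrum of the sphere, as in \cite{KT}.

\begin{lem}\label{lem:radial}
Let $N\ge C$. Let $h$ be a smooth function on an open interval $I$, such that
\[ h'\ge N/2,\qquad0\le h''\le2h',\qquad h''+\dist(h'-d/2,\Z)\ge1/2. \]
Let $\phi(x)=h(\log|x|)$. Then for all $w\in C_c^\infty(\{\log|x|\in I\})$,
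\[ \big\|(1+h'')^{1/2}|x|^{-1}\nabla w\big\|_\phi+N\big\||x|^{-2}w\big\|_\phi\le C\|\Delta w\|_\phi. \]
\end{lem}

\begin{proof}
Let $t=\log|x|$. On spherical harmonics of degree $\ell$, the operator $|x|^2\Delta$ is $(\partial_t-\ell)(\partial_t+\ell+d-2)$. Let $w_\ell(t)$ be one coefficient of $w$, and set
\[ v=e^{h+\frac{d-4}2t}w_\ell,\qquad a=h'+\tfrac{d-4}2+\ell,\qquad b=h'-\tfrac d2-\ell,\qquad g=(\partial_t-b)v. \]
The contribution of $w_\ell$ to $\|\Delta w\|_\phi$ is the $L^2(dt)$ norm of $F=(\partial_t-a)g$. We use twice the identity
\[ \|(\partial_t-b)u\|^2=\|u'\|^2+\int(b^2+b')u^2. \]
With $a$ in place of $b$, it gives $\|ag\|\le\|F\|$. With $u=av$, it gives
\[ \|(b^2+h'')^{1/2}av\|\le\|ag\|+\|h''v\|\le\|F\|+CN^{-1/2}\|(h'')^{1/2}av\|, \]
because $h''\le Ca^2/N$. The last term can be absorbed. By the gap condition, $b^2+h''\ge c(1+h'')$. Hence
\[ \|(1+h'')^{1/2}av\|+\|(1+h'')^{1/2}g\|\le C\|F\|. \]
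Since $a\ge c(N+\ell)$ and $e^{h+\frac{d-4}2t}w_\ell'=g-(\ell+d-2)v$, the result follows by summing over the harmonics.
\end{proof}

\section{Some properties of the weight}\label{s:weight}

\subsection{Definition}

Let $K$ be a large parameter, and let $X$ be a set of $J$ points. We set
\begin{equation}\label{eq:parameters}
m=K^6\log^{10}J,\qquad N=12\,m\log^2J,\qquad D=J^3.
\end{equation}
We assume that $J$ is so large that $N\le J$. The constants below do not depend on $K$, $J$ or $X$.

For $y\in X$ and $r>0$, let $n(y,r)$ be the number of points of $X$ in the closed ball $\overline B(y,r)$, and define
\[ a_y(r)=m\Big(1-\frac{n(y,r/D)}{n(y,Dr)}\Big)\ge0. \]
This function has compact support in $(0,+\infty)$. Since $1-1/s\le\log s$,
\[ \int_0^\infty a_y(r)\frac{dr}r\le m\int_0^\infty\log\frac{n(y,Dr)}{n(y,r/D)}\,\frac{dr}r=2m\log D\log J=\frac N2. \]
Let $N_y=N-\int a_y(r)\,dr/r\ge N/2$, and
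\[ h_y(t)=N_y\,t+\frac12\int_0^\infty a_y(r)\log(r^2+e^{2t})\frac{dr}r,\qquad\phi(x)=\sum_{y\in X}h_y(\log|x-y|). \]
We have $N/2\le h_y'\le N$ and
\begin{equation}\label{eq:hsecond}
h_y''(t)=\int_0^\infty a_y(r)\frac{2r^2e^{2t}}{(r^2+e^{2t})^2}\frac{dr}r\in[0,2h_y'(t)].
\end{equation}
The Hessian of $h(\log|x|)$ has the eigenvalue $(h''-h')|x|^{-2}$ in the radial direction, and $h'|x|^{-2}$ in the other ones. Therefore
\begin{equation}\label{eq:bounds}
\kappa_\phi\ge\varkappa,\qquad|\nabla^j\phi|\le CNG_j\quad(1\le j\le4),
\end{equation}
where
\[ \varkappa(x)=\sum_{y\in X}\frac{h_y''(\log|x-y|)}{|x-y|^2},\qquad G_j(x)=\sum_{y\in X}\frac1{|x-y|^j}. \]
By \eqref{eq:hsecond}, the functions $\varkappa$ and $G_j$ vary by a bounded factor on each ball $B(x,\delta(x)/2)$. We also note that
\begin{equation}\label{eq:G}
\delta^{-j}\le G_j\le\delta^{1-j}G_1,\qquad G_3\le G_2^{3/2}.
\end{equation}

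\subsection{A dichotomy}

At each point, either the weight is substantially convex, or a single tight cluster dominates its gradient.

\begin{lem}\label{lem:dichotomy}
At every $x\notin X$, at least one of the following holds:
\[ \mathrm{(i)}\quad\varkappa(x)\ge c\,mG_2(x),\qquad\qquad\mathrm{(ii)}\quad|\nabla\phi(x)|\ge c\,NG_1(x). \]
\end{lem}

\begin{proof}
Write $\delta=\delta(x)$ and $X'=X\cap B(x,J^2\delta)$. The points outside $X'$ contribute at most $G_j/J$ to $G_j$, for $j=1,2$. Say that $y\in X'$ is \emph{light} if $a_y(r)\ge m/2$ for all $r\in[|x-y|,2|x-y|]$. In that case $h_y''(\log|x-y|)\ge cm$ by \eqref{eq:hsecond}. If all the points of $X'$ are light, then (i) holds.

If $y\in X'$ is not light, then $n(y,r/D)>\frac12n(y,Dr)$ for some $r\in[\delta,2J^2\delta]$. Hence $\overline B(y,2\delta/J)$ contains more than half of the points of $X\cap B(x,2J^2\delta)$. Any two such balls meet. Fix one such point $y_*$, and let
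\[ H=X\cap\overline B(y_*,4\delta/J),\qquad\mathcal L=X'\setminus H,\qquad R=|x-y_*|\ge\delta. \]
All the points of $\mathcal L$ are light, and $\#\mathcal L\le2\#H$.

Assume first that $\sum_{y\in\mathcal L}|x-y|^{-1}\le\#H/(10R)$. Then $G_1\le2\#H/R$. In the sum
\[ \nabla\phi(x)=\sum_{y\in X}h_y'(\log|x-y|)\frac{x-y}{|x-y|^2}, \]
the points of $H$ contribute at least $\frac25N\#H/R$ in the direction of $x-y_*$. The other points contribute at most $(\frac1{10}+\frac2J)N\#H/R$ in norm. So (ii) holds.

In the opposite case, the Cauchy--Schwarz inequality gives
\[ \sum_{y\in\mathcal L}|x-y|^{-2}\ge\frac{(\#H)^2}{100R^2\,\#\mathcal L}\ge\frac{\#H}{200R^2}. \]
The left-hand side is then at least $cG_2$, and (i) holds.
\end{proof}

\subsection{The necks}

We now locate the regions where the convexity may be small.

\begin{lem}\label{lem:convex}
Let $y\ne z$ be points of $X$, let $s=|y-z|$, and let $\rho\in[s/(10^3D),10^3Ds]$. Then
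\[ \sum_{y'\in X\cap B(y,\rho/2)}h_{y'}''(\log\rho)\ge cm. \]
\end{lem}

\begin{proof}
Let $r\in[2s/D,Ds/3]$ and $Y=X\cap\overline B(y,r/D)$. We claim that $\sum_{y'\in Y}a_{y'}(r)\ge m/4$. This is clear if $a_y(r)\ge m/2$. Otherwise $n(y,Dr)<2\#Y$. For $y'\in Y$ we have $r/D<|y'-z|\le Dr$, so $n(y',Dr)\ge n(y',r/D)+1$, and
\[ a_{y'}(r)\ge\frac m{2n(y',r/D)}\ge\frac m{2n(y,Dr)}\ge\frac m{4\#Y}. \]
This proves the claim. The interval $[2s/D,Ds/3]$ contains an interval $[r_0,2r_0]$ with $r_0$ comparable to $\rho$. We conclude by \eqref{eq:hsecond}.
\end{proof}

For a nonempty subset $Y\subset X$, let $\rho_-=\diam Y$ and $\rho_+=\dist(Y,X\setminus Y)$, with $\rho_+=+\infty$ if $Y=X$. We say that $Y$ is \emph{isolated} if $\rho_+\ge400D^2\rho_-$. Single points and $X$ itself are isolated. For each isolated $Y$, we choose $y_Y\in Y$ and define its \emph{neck} and its \emph{core} by
\begin{align*}
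A_Y&=\{x:\ 5D\rho_-<|x-y_Y|<\rho_+/(5D)\},\\
A_Y'&=\{x\in A_Y:\ 20D\rho_-\le|x-y_Y|\le\rho_+/(20D)\}.
\end{align*}
If $x\in A_Y$, then $\delta(x)$ is comparable to $|x-y_Y|$ and $Y=X\cap B(x,2\delta(x))$. In particular, the necks are pairwise disjoint. We set $h_Y=\sum_{y\in Y}h_y$.

\begin{lem}\label{lem:necks}
1) If $x\notin X$ belongs to no core, then $\varkappa(x)\ge cm\,\delta(x)^{-2}$.

2) Let $Y$ be isolated. There are constants $\gamma_Y$ and $s_Y$ such that, for $x\in A_Y$ and $t=\log|x-y_Y|$,
\[ |\phi(x)-h_Y(t)-\gamma_Y|\le C,\qquad|h_Y'(t)-s_Y|\le h_Y''(t). \]
If moreover $e^t\le40D\rho_-$ or $e^t\ge\rho_+/(40D)$, then $h_Y''(t)\ge cm$.
\end{lem}

\begin{proof}
1) Let $\delta=\delta(x)$ and let $y\in X$ be a closest point to $x$. Suppose that no $z\in X$ satisfies $\delta/(10^3D)\le|y-z|\le10^3D\delta$. Then $Y=X\cap B(y,\delta)$ has $\rho_-\le2\delta/(10^3D)$ and $\rho_+\ge999D\delta$. So $Y$ is isolated and $x\in A_Y'$, a contradiction. Hence Lemma~\ref{lem:convex} applies with $\rho=\delta$. This gives the result, since $|x-y'|$ is comparable to $\delta$ for $y'\in B(y,\delta/2)$.

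2) For $y\in Y$, replacing $|x-y|$ by $|x-y_Y|$ changes $h_y(\log|x-y|)$ by $O(N/D)$. For $y\notin Y$, the same holds when $|x-y|$ is replaced by $|y_Y-y|$. Since $NJ\le D$, the first inequality follows.

For $y\in Y$, the function $a_y$ vanishes on $(D\rho_-,\rho_+/D)$. Let
\[ s_Y=\sum_{y\in Y}\Big(N_y+\int_0^{D\rho_-}a_y(r)\frac{dr}r\Big),\qquad\theta(r)=\frac{e^{2t}}{r^2+e^{2t}}. \]
Then
\[ |h_Y'(t)-s_Y|\le\sum_{y\in Y}\int a_y\min(\theta,1-\theta)\frac{dr}r\le\sum_{y\in Y}\int a_y\,2\theta(1-\theta)\frac{dr}r=h_Y''(t). \]
For the last statement, we apply Lemma~\ref{lem:convex} with $y=y_Y$ and $\rho=e^t$. In the first case we take $z\in Y$ with $|z-y_Y|\in[\rho_-/2,\rho_-]$. In the second case we take $z\notin Y$ with $|z-y_Y|\in[\rho_+,2\rho_+]$.
\end{proof}

It remains to move the slopes $s_Y$ away from the spectrum. For each isolated $Y$, choose $\theta_Y\in[0,1)$ such that $s_Y+\theta_Y-d/2\in\Z+\frac12$. Let $\omega_Y$ be the continuous function which is equal to $\theta_Y\log|x-y_Y|$ on $A_Y$ and is constant on each component of the complement of $A_Y$ in $\R^d\setminus\{y_Y\}$. Our final weight is
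\[ \psi=\phi+\sum_Y\omega_Y. \]
Since the necks are disjoint and connected, we have $|\nabla(\psi-\phi)|\le C/\delta$, and $\psi-\phi-\omega_Y$ is constant on $A_Y$. Furthermore,
\begin{equation}\label{eq:growth}
e^\psi=O(\delta^{N/2})\quad\text{near }X,\qquad e^\psi=O(|x|^{NJ+1})\quad\text{at infinity}.
\end{equation}
The implicit constants in \eqref{eq:growth} depend on $X$, which will be harmless.

\section{The general result}\label{s:general}

\subsection{A Carleman estimate with many poles}

\begin{prop}\label{prop:carleman}
There exists $C_0=C_0(d)$ such that, if $K\ge C_0$ and $N\le J$, then
\[ K\|\delta^{-2}w\|_\psi\le C_0\|\Delta w\|_\psi\qquad\text{for all }w\in C_c^\infty(\R^d\setminus X). \]
\end{prop}

\begin{proof}
Let $c_1=c_1(d)>0$ be small. We choose balls $B_i=B(x_i,c_1\delta(x_i))$ with bounded overlap and with centers outside $X$ and the cores, such that the balls $\frac12B_i$ cover the complement of $X$ and of the cores. Let $\Omega=\bigcup B_i$, and
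\[ T(w)^2=\|\delta^{-2}w\|_\psi^2+\|\mathbf 1_\Omega\,\delta^{-1}\nabla w\|_\psi^2. \]
We first prove that
\begin{equation}\label{eq:localest}
K\,T(w)\le C\|\Delta w\|_\psi
\end{equation}
when $w$ is supported in one neck or in one ball $B_i$.

\emph{Step 1. Necks.} On $A_Y$, the weight $\psi$ differs from $h(\log|x-y_Y|)$, where $h(t)=h_Y(t)+\theta_Yt$, by a constant and a bounded function. By Lemma~\ref{lem:necks} and the choice of $\theta_Y$, the function $h$ satisfies the assumptions of Lemma~\ref{lem:radial}. The centers $x_i$ are outside $A'_Y$, so the last statement of Lemma~\ref{lem:necks} gives $h''\ge cm\ge cK^2$ on $\Omega\cap A_Y$. Since $N\ge K$, Lemma~\ref{lem:radial} gives \eqref{eq:localest}.

\emph{Step 2. Balls with a large gradient.} On $B_i$, the oscillation of $\psi-\phi$ is bounded, so we can work with $\phi$. In this step and the next one, $\delta$ and $G_j$ are evaluated at $x_i$.

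Assume that $x_i$ satisfies (ii) of Lemma~\ref{lem:dichotomy}. By \eqref{eq:bounds} and \eqref{eq:G}, we have $|\nabla^j\phi|\le CNG_1\delta^{1-j}$ on $B(x_i,\delta/2)$. If $c_1$ is small enough, it follows that $|\nabla\phi|\ge cNG_1$ on $B_i$. By Lemma~\ref{lem:necks} 1), $\kappa_\phi\ge cm\delta^{-2}$ on $B_i$. After scaling, Lemma~\ref{lem:regular} applies with $M=CNG_1\delta$ and $\kappa=cm$. This gives \eqref{eq:localest}.

\emph{Step 3. The other balls.} Assume that $x_i$ satisfies (i). On $B(x_i,\delta/2)$ we have $\kappa_\phi\ge2\kappa$ and $|\phi''|\le\mu$, with
\[ \kappa=c\,mG_2,\qquad\mu=CNG_2. \]
Let $\varrho=K\mu^{1/2}/\kappa=CKN^{1/2}m^{-1}G_2^{-1/2}$. By \eqref{eq:parameters} and \eqref{eq:G}, we have $\varrho\le CK^{-2}\delta$, and on $B(x_i,\delta/2)$,
\[ \varrho^3|\nabla^3\phi|\le CK^3N^{5/2}m^{-3}\le CK^3m^{-1/2}\log^5J=C. \]
So on each ball of radius $\varrho$ centered in $B_i$, the weight $\phi$ differs by a bounded function from its Taylor polynomial of degree $2$ at the center. Also $\kappa\ge K^2\varrho^{-2}$, because $\kappa\le\mu$. For $u$ supported in such a ball, Lemma~\ref{lem:quadratic} gives
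\[ K\big(\varrho^{-1}\|\nabla u\|_\phi+\varrho^{-2}\|u\|_\phi\big)\le C\|\Delta u\|_\phi. \]
We apply this to $u=\chi w$, where $\chi$ ranges over a family of cutoff functions at scale $\varrho$ with bounded overlap, and we sum the squares. The commutators contribute $C(\varrho^{-1}\|\nabla w\|_\phi+\varrho^{-2}\|w\|_\phi)$, which is absorbed for $K$ large. Since $\varrho\le\delta$, we obtain \eqref{eq:localest}.

\emph{Step 4. Patching.} Let $\chi_i\in C_c^\infty(B_i)$ be equal to $1$ on $\frac12B_i$. Let $\chi_Y$ be supported in $A_Y$ and equal to $1$ near $A_Y'$. We choose all these functions so that $|\nabla^j\chi|\le C\delta^{-j}$ for $j\le2$. Their supports have bounded overlap, their gradients vanish outside $\Omega$, and the sets where they equal $1$ cover $\R^d\setminus X$. Applying \eqref{eq:localest} to each $\chi w$ and summing the squares, we get
\[ K^2T(w)^2\le C\|\Delta w\|_\psi^2+C\,T(w)^2. \]
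The last term is absorbed for $K$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{th:linear}}

We choose $K=2C_0A$. Adding points to $X$ decreases $\delta$, and $w$ is locally bounded outside $X$, so this preserves the assumptions. We may therefore assume that $J\ge J_0(d,A)$, so that $2A+4<N\le J$. Since $NJ=12K^6J\log^{12}J$, it suffices to show that $w=O(|x|^{-NJ-d})$ implies $w=0$.

By density, Proposition~\ref{prop:carleman} holds for $H^2$ functions with compact support in $\R^d\setminus X$. Let $\chi$ be a standard cutoff, equal to $1$ where $\delta\ge2\e$ and $|x|\le R$, and to $0$ where $\delta\le\e$ or $|x|\ge2R$. Then
\[ 2A\|\delta^{-2}\chi w\|_\psi\le A\|\delta^{-2}\chi w\|_\psi+\|[\Delta,\chi]w\|_\psi. \]
We estimate $\nabla w$ on the support of $\nabla\chi$ by Caccioppoli's inequality. With \eqref{eq:growth}, this gives
\[ \|[\Delta,\chi]w\|_\psi=O\big(\e^{\frac N2-A-2+\frac d2}\big)+O\big(R^{-1-\frac d2}\big). \]
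Letting $\e\to0$ and $R\to+\infty$, we conclude that $w=0$. \qed

\section{Applications}\label{s:appl}

\subsection{Determination by the tail}

We use the classical $\e$-regularity estimate, which follows from the Brezis--Kato argument \cite{BrK} and elliptic regularity. There exists $\e_0\in(0,\E(W))$ such that every solution of \eqref{eq:ell} satisfies
\begin{equation}\label{eq:epsreg}
\int_{B(x,r)}|Q|^{2^*}\le\e_0\quad\Longrightarrow\quad|Q(x)|^{p-1}\le Cr^{-2}.
\end{equation}

\begin{lem}\label{lem:points}
Let $Q_1,Q_2$ be solutions of \eqref{eq:ell} of energy at most $\Lambda$, not both zero. There is a nonempty set $X$ of at most $2\Lambda/\e_0$ points such that
\[ |Q_1|^{p-1}+|Q_2|^{p-1}\le C\dist(\cdot,X)^{-2}. \]
\end{lem}

\begin{proof}
Let $r(x)$ be the smallest radius such that $\int_{B(x,r)}(|Q_1|^{2^*}+|Q_2|^{2^*})=\e_0$. The function $r$ is positive and $1$-Lipschitz, and it tends to $+\infty$ at infinity. We choose $x_j$ inductively as a minimizer of $r$ among the points $x$ such that $B(x,r(x))$ is disjoint from the balls $B(x_i,r(x_i))$, $i<j$. The process stops after at most $2\Lambda/\e_0$ steps. Let $X$ be the set of chosen points.

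For any $x$, let $j$ be the first index such that $B(x,r(x))$ meets $B(x_j,r(x_j))$. Then $r(x_j)\le r(x)$, so $\dist(x,X)\le2r(x)$. We conclude by \eqref{eq:epsreg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tail}]
The function $w=Q_1-Q_2$ is locally bounded and solves
\begin{equation}\label{eq:difference}
\Delta w+Vw=0,\qquad V=p\int_0^1|Q_2+sw|^{p-1}ds.
\end{equation}
By Lemma~\ref{lem:points}, $|V|\le C\dist(\cdot,X)^{-2}$ with $\#X\le C\Lambda$. Theorem~\ref{th:linear} applies with a constant $A$ depending only on $d$, and gives the statement at infinity. The statement at $x_0$ follows by a Kelvin transform centered at $x_0$. The bound on the degree is the case $Q_2=0$. The proof of 2) is the same, with $V=p|Q|^{p-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multipoles}]
Let $P_\ell$ be the projection on spherical harmonics of degree $\ell$. By \cite[Theorem 1.2]{CL}, the function $Q_L$ in \eqref{eq:multipoles} satisfies $r^{d-2+\ell}P_\ell(Q-Q_L)(r\,\cdot)\to0$ for each $\ell$. That is,
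\[ Y_\ell=\lim_{r\to+\infty}r^{d-2+\ell}P_\ell Q(r\,\cdot). \]
Let $Q_1\ne Q_2$ be solitons of energy at most $\Lambda$. The Kelvin transform of their difference solves an equation of the form \eqref{eq:difference}. By Theorem~\ref{th:tail} and the theorem of Bers, $Q_1-Q_2$ has an expansion \eqref{eq:degree} with $P\ne0$ and $k\le C\mathcal N(\Lambda)$. The multipoles of degree $k$ of $Q_1$ and $Q_2$ then differ by the restriction of $P$ to the sphere.
\end{proof}

\subsection{The Morse index}

\begin{proof}[Proof of Proposition~\ref{prop:index}]
The form $\int|\nabla v|^2-2p|Q|^{p-1}v^2$ is negative definite on a space of dimension $\ind Q+\nul Q$. By the Cwikel--Lieb--Rozenblum inequality \cite[Theorem XIII.12]{RS}, this dimension is at most $C\int|Q|^{(p-1)d/2}=C\E(Q)$.

For the lower bound, let $\chi\ge0$ be Lipschitz with compact support, and let $I=\int|Q|^{2^*}\chi^d$. The equation and H\"older's inequality give, for $v=Q\chi^{d/2}$,
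\[ \langle L_Qv,v\rangle=\frac{d^2}4\int Q^2\chi^{d-2}|\nabla\chi|^2-(p-1)I\le\frac{d^2}4I^{\frac{d-2}d}\|\nabla\chi\|_{L^d}^2-(p-1)I. \]
This is negative if $I>C\|\nabla\chi\|_{L^d}^d$.

We now use \cite[Theorem 1.1]{GNY}. For a finite nonatomic measure $\mu$ on $\R^d$ and $k\ge1$, there are $k$ annuli $\{r_i\le|x-a_i|<R_i\}$, with $r_i\ge0$, each of measure at least $c\mu(\R^d)/k$, such that the annuli $\{r_i/2\le|x-a_i|<2R_i\}$ are disjoint. We take $\mu=|Q|^{2^*}dx$. Let $\chi_i$ be a radial cutoff which equals $1$ on the $i$-th annulus, vanishes outside the enlarged one, and satisfies $\|\nabla\chi_i\|_{L^d}\le C$. If $k\le c\,\E(Q)$, we obtain $k$ negative directions with disjoint supports. Since $\langle L_QQ,Q\rangle<0$, we also have $\ind Q\ge1$, and the result follows.
\end{proof}

\subsection{Solitons with fast decay}

By stereographic projection, \eqref{eq:ell} is equivalent to
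\[ \mathcal Lu=|u|^{p-1}u\quad\text{on }\Sp^d,\qquad\mathcal L=-\Delta_{\Sp^d}+\tfrac{d(d-2)}4. \]
We write the points of $\Sp^d$ as $(z_1,z_2,x')\in\C\times\C\times\R^{d-3}$.

Let $\Gamma$ be a compact subgroup of $O(d+1)$ and $\sigma:\Gamma\to\{\pm1\}$ a continuous homomorphism. Assume that the space $H_\Gamma$ of the $u\in H^1(\Sp^d)$ such that $u\circ\gamma=\sigma(\gamma)u$ for all $\gamma\in\Gamma$ is not zero, and let
\[ E_\Gamma=\inf_{u\in H_\Gamma\setminus\{0\}}\Big(\frac{\langle\mathcal Lu,u\rangle}{\|u\|_{L^{2^*}}^2}\Big)^{d/2}. \]
Consider a minimizing sequence with $\int|u_n|^{2^*}=E_\Gamma$. By Ekeland's principle, after modifying it by $o(1)$ in $H_\Gamma$, we have $\mathcal Lu_n-|u_n|^{p-1}u_n\to0$ in $H^{-1}$. The concentration-compactness analysis of such sequences \cite{Struwe} gives the following alternative, along a subsequence.
\begin{enumerate}
\item[(a)] The sequence $u_n$ converges weakly to a nonzero solution on $\Sp^d$, which belongs to $H_\Gamma$.
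\item[(b)] There are $x_n\in\Sp^d$ and $\e_n\to0$ such that $\e_n^{(d-2)/2}u_n(\exp_{x_n}(\e_n\,\cdot))$ converges locally weakly to a soliton.
\end{enumerate}
In both cases the limit has energy at most $E_\Gamma$. In case (b), if the orbit of $x_n$ contains $\nu$ points whose mutual distances are much larger than $\e_n$, then Fatou's lemma gives
\begin{equation}\label{eq:copies}
\nu\,\E(W)\le E_\Gamma.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:examples} 1)]
Let $\Gamma$ be generated by the maps which fix $x'$ and send $(z_1,z_2)$ to
\[ (e^{i\theta}z_1,e^{i\theta}z_2)\quad(\theta\in\R),\qquad(e^{i\pi/k}z_1,z_2),\qquad(\bar z_1,\bar z_2). \]
Let $\sigma$ be the character by which $\operatorname{Im}(z_1\bar z_2)^k$ transforms. The elements of $H_\Gamma$ vanish on the boundary of the wedge $\Sigma=\{0<\arg(z_1\bar z_2)<\pi/k\}$. Replacing $u_n$ by $|u_n|$ on $\Sigma$ and extending by symmetry, we may start from a minimizing sequence which is nonnegative on $\Sigma$.

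In case (b), \eqref{eq:copies} and the invariance under the circle force $|z_1(x_n)|+|z_2(x_n)|=O(\e_n)$. So $d\ge4$, and we may move $x_n$ to the set $\{z_1=z_2=0\}$, which is fixed by $\Gamma$. In both cases, we obtain a nonzero solution, on $\Sp^d$ or on $\C^2\times\R^{d-4}$, which is nonnegative on $\Sigma$ and vanishes on its boundary.

Consider a point with $z_1=0$ and $z_2>0$. The leading harmonic polynomial of the solution at this point is nonnegative on the tangent cone $\{0<\arg z_1<\pi/k\}$ and vanishes on its boundary. Its restriction to the unit sphere is then a first Dirichlet eigenfunction of the corresponding lune. Hence it is a multiple of $\operatorname{Im}z_1^k$. Sending this point to infinity by a conformal map, we get a soliton of degree $k$.
\end{proof}

For the second part we use a finite group, whose orbits form a closed double helix with opposite signs on its two strands. Let $q$ be an odd integer, and let $\Gamma$ be the cyclic group of order $2kq$ generated by
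\[ g(z_1,z_2,x')=\big(e^{\frac{i\pi}{kq}}z_1,\ -e^{\frac{i\pi}q}z_2,\ x'\big),\qquad\sigma(g)=-1. \]
Note that $g^q(z_1,z_2,x')=(e^{i\pi/k}z_1,z_2,x')$ and $\sigma(g^q)=-1$.

\begin{lem}\label{lem:helix}
There is an odd integer $q=q(d)$ such that $E_\Gamma<2kq\,\E(W)$ for all $k\ge1$.
\end{lem}

\begin{proof}
Let $x_0=(1+k^2)^{-1/2}(k,1,0)$ and $x_j=g^jx_0$ for $-kq<j\le kq$. We first show that, for $q$ large,
\begin{equation}\label{eq:interaction}
\mathcal I:=\sum_{j\ne0}(-1)^j|x_j-x_0|^{2-d}>0.
\end{equation}
Up to a common positive factor, $|x_j-x_0|^{2-d}$ equals $F_+(|j|/q)$ for $j$ even and $F_-(|j|/q)$ for $j$ odd, where
\[ F_+(t)=\Big(k^2\sin^2\frac{\pi t}{2k}+\sin^2\frac{\pi t}2\Big)^{\frac{2-d}2},\qquad F_-(t)=\Big(k^2\sin^2\frac{\pi t}{2k}+\cos^2\frac{\pi t}2\Big)^{\frac{2-d}2}. \]
The function $k\sin\frac{\pi t}{2k}$ is increasing on $[0,k]$, where it lies between $t$ and $\pi t/2$. Therefore $F_-\le C$ on $[0,k]$, $F_+(t)\ge c/t$ on $(0,1]$, and $F_-(t+1)\le F_+(t)$ for $0<t\le k-1$.

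Each odd $j$ with $|j|>2q$ is thus compensated by the even index of the same sign and of modulus $|j|-q>q$. The remaining odd indices contribute at least $-Cq$. The even indices with $0<|j|\le q$ have not been used, and they contribute at least $cq\log q$. This proves \eqref{eq:interaction} for $q\ge q(d)$, uniformly in $k$.

Now fix $k$ and $q$. Let $U_0$ be the positive solution on $\Sp^d$ which is radial about $x_0$ and concentrated there at scale $\e$. Let $U_j=U_0\circ g^{-j}$ and $u=\sum_j(-1)^jU_j\in H_\Gamma$. For $i\ne j$, one has $\int U_i^pU_j=(c_d+o(1))\e^{d-2}|x_i-x_j|^{2-d}$ as $\e\to0$, with $c_d>0$. The standard expansions for separated bubbles (see \cite{Bahri,CPW}) give
\begin{align*}
\langle\mathcal Lu,u\rangle&=2kq\big(\E(W)+c_d\,\mathcal I\,\e^{d-2}+o(\e^{d-2})\big),\\
\int|u|^{2^*}&=2kq\big(\E(W)+2^*c_d\,\mathcal I\,\e^{d-2}+o(\e^{d-2})\big).
\end{align*}
Hence
\[ \frac{\langle\mathcal Lu,u\rangle}{\|u\|_{L^{2^*}}^2}=\big(2kq\,\E(W)\big)^{2/d}\Big(1-\frac{c_d\,\mathcal I}{\E(W)}\e^{d-2}+o(\e^{d-2})\Big), \]
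and the result follows for $\e$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:examples} 2)]
Consider case (b) for this group. If $|z_1(x_n)|/\e_n\to+\infty$, the $2kq$ points of the orbit of $x_n$ are at mutual distances much larger than $\e_n$. Then \eqref{eq:copies} contradicts Lemma~\ref{lem:helix}. So, along a subsequence, we may move $x_n$ to the set $\{z_1=0\}$, which is fixed by $g^q$. In case (a), we use a stereographic projection from a point of this set.

In both cases we obtain a soliton $Q$ on $\C\times\R^{d-2}$ such that
\[ \E(Q)\le2kq\,\E(W),\qquad Q(e^{i\pi/k}z,x'')=-Q(z,x''). \]
The polynomial $P$ in \eqref{eq:degree} has the same symmetry. It therefore contains only monomials $z^a\bar z^b(x'')^\gamma$ with $a-b\equiv k\pmod{2k}$, and its degree is at least $k$.
\end{proof}

\end{document}
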